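\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\title[Dolbeault Langlands in genus zero and one]{The Dolbeault geometric Langlands equivalence in genus zero and one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Aff}{\mathbb{A}^1}
\newcommand{\LG}{{}^{L}G}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Hig}{\mathrm{Higgs}}
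\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\LS}{\mathrm{Locsys}}
\newcommand{\Po}{\mathrm{Poinc}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\LL}{L}
\DeclareMathOperator{\IndL}{IndL}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\FD}{FD}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\newcommand{\git}{/\!\!/}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \textit{#2}}

\begin{document}

\begin{abstract}
P\u{a}durariu and Toda proved that the limit category of the stack of $G$-Higgs bundles is compactly generated and decomposes into quasi-BPS categories. They conjectured that it is equivalent to the derived category of semistable Higgs bundles for the Langlands dual group. We prove this equivalence for every semisimple group on a complex curve of genus zero or one, without restricting the Hitchin base, both with and without nilpotent singular supports. For reductive groups, we obtain all central weights in genus zero and torsion central weights in genus one. The proof degenerates the de Rham geometric Langlands equivalence by means of mixed Hodge modules.
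\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
In this paper, we prove the Dolbeault geometric Langlands equivalence of Donagi--Pantev~\cite{DoPa}, as formulated by P\u{a}durariu--Toda~\cite{PT}, for all semisimple groups in genus zero and one. We work over $\CC$.

Let $C$ be a smooth projective curve of genus $g$, and let $G$ be a connected reductive group with Langlands dual $\LG$. For $(\chi,w)\in\pi_1(G)\times Z(G)^{\vee}$, the \textit{ind-limit category}
\[
\IndL(\Hig_G(\chi))_w\subset\IndCoh(\Hig_G(\chi))_w
\]
is defined in~\cite{PT} by weight conditions along maps from $B\Gm$ to the derived stack of all Higgs bundles. The main theorem of that paper is the following.

\begin{thm}\emph{(\cite[Theorems~1.2, 1.15]{PT})}\label{thm:PT}
The category $\IndL(\Hig_G(\chi))_w$ is compactly generated. Its subcategory of compact objects $\LL(\Hig_G(\chi))_w$ has a semiorthogonal decomposition into quasi-BPS categories of Levi subgroups, indexed by the Harder--Narasimhan strata.
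\end{thm}

This describes the limit category up to the gluing of the summands. For $g\leq1$ we identify the whole category.

\begin{thm}\emph{(Section~\ref{sec:proof})}\label{thm:main}
Suppose that $g\leq 1$. If $g=1$, assume that $w$ is torsion, which is automatic if $G$ is semisimple. Then there is an equivalence
\begin{equation}\label{eq:main}
\IndCoh(\Hig_{\LG}(w)^{\sst})_{-\chi}\simeq\IndL(\Hig_G(\chi))_w .
\end{equation}
It restricts to an equivalence of the subcategories with nilpotent singular supports
\[
\IndCoh_{\mathcal N}(\Hig_{\LG}(w)^{\sst})_{-\chi}\simeq\IndL_{\mathcal N}(\Hig_G(\chi))_w .
\]
\end{thm}

These are the equivalences of~\cite[Conjectures~1.1, 1.17]{PT}. The theorem includes, for every reductive group, the case $w=0$, which is the classical limit of the de Rham correspondence proposed there.

\subsection{Hecke operators and Whittaker normalization}
In~\cite{PT}, Hecke operators for general $G$ are constructed for minuscule coweights. We construct them for all representations of $\LG$, and they define the equivalence. Let $\M_0$ be the union of the stacks $\Hig_{\LG}(w)^{\sst}$ with $w$ torsion.

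\begin{thm}\emph{(Proposition~\ref{prop:action}, Theorem~\ref{thm:equiv})}\label{thm:hecke}
Suppose that $g\leq1$. The associated graded Hecke functors extend to an action of $\Perf(\M_0)$ on the direct sum of the categories $\LL(\Hig_G(\chi))_w$ with $w$ torsion. The direct sum of the equivalences~\eqref{eq:main} is $\Perf(\M_0)$-linear, and it sends $\OO_{\M_0}$ to the associated graded of the vacuum Poincar\'e sheaf.
\end{thm}

\subsection{Relation to previous work}
For $g=0$ and $G\in\{\GL_r,\mathrm{SL}_r,\mathrm{PGL}_r\}$, the K-theoretic version of~\eqref{eq:main} is~\cite[Corollary~1.4]{PT}. For $g=1$ and the same groups, the equivalence of the individual quasi-BPS summands is expected in~\cite{PT} to follow from work of Cautis--P\u{a}durariu--Toda. For $g\geq2$, Toda~\cite{TodaGL2,TodaA} proved the version with nilpotent singular supports in type $A$ over an open subset of the Hitchin base, extending Arinkin's theorem~\cite{Ar} on the elliptic locus. An equivalence over the whole base for $\GL_2$-Higgs bundles twisted by a line bundle of degree greater than $2g$ is announced in~\cite{TodaS}. The decomposition in Theorem~\ref{thm:PT} and its spectral counterpart were extended to more general stacks in~\cite{TodaL,BPT}. To our knowledge, \eqref{eq:main} has not been proved in the literature over the whole Hitchin base for a non-abelian group.

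Associated graded modules of Hodge modules are used in related settings in~\cite{PS,CDK}, and for the Satake category in~\cite{Fe,Li}. Our functor is the filtered version of the one in~\cite{GLC1}. The vanishing of exterior powers in Section~\ref{sec:hecke} is modeled on the vanishing conjecture of~\cite{FGV}. The approximation by proper maps in Lemma~\ref{lem:proper} follows an idea of~\cite{DM}.

\subsection{Strategy of the proof}
Both sides of~\eqref{eq:main} deform over $\Spec\CC[\hbar]$, and we construct a functor over this base. At $\hbar=1$ it is the de Rham equivalence of~\cite{GLC1,GLC5}. So it can only fail to be an equivalence at $\hbar=0$ because of $\hbar$-torsion. Two statements about Hodge modules exclude this.
\begin{itemize}
\item Their associated graded modules lie in the limit category, and detect its non-zero objects (Section~\ref{sec:limit}).
\item Filtered Ext groups out of a Hodge module with nilpotent characteristic variety have no $\hbar$-torsion (Section~\ref{sec:strict}).
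\end{itemize}
In genus at most one, the action of $\Gm$ contracts the spectral side onto unitary local systems. Near these, Hecke operators reduce every computation to the nilpotent case (Section~\ref{sec:functor}).

\subsection{What remains open}
Theorem~\ref{thm:main} falls short of the full conjecture. We do not treat $g\geq2$. We also do not treat general non-torsion $w$ in genus one, for which our method would need a twisted de Rham equivalence. Finally, we do not prove that our equivalence is linear over the Hitchin base, or that it matches the semiorthogonal decompositions of the two sides, as is further predicted in~\cite[Conjectures~7.4, 1.3]{PT}.

\section{Preliminaries}
In this section, we fix notation and state the results which we use. From now on $g\leq1$. Generation of a small category includes taking direct summands. A \textit{closed point} of a variety means a $\CC$-point.

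\subsection{Filtered D-modules}
We set $\Lambda=\CC[\hbar]$. We call the Rees grading the \textit{level}, to distinguish it from weights of stabilizer groups. It takes values in $\frac12\mathbb Z$, and $\hbar$ has level one. A complex of $\Lambda$-modules, or of sheaves over $\Spec\Lambda$, is \textit{strict} if its cohomology has no $\hbar$-torsion. A strict graded complex which vanishes at $\hbar=1$ is zero.

Let $\FD(\X)=\IndCoh(\X_{\Hod})$ be the category of filtered D-modules, see~\cite[Section~4.3]{PT} and~\cite{GR}. On a smooth scheme, its objects are complexes of graded modules over the Rees algebra of differential operators. For $F\in\FD(\X)$, we write $F_0$ for the associated graded complex on $\Omega_{\X}$ and $F_1$ for the underlying D-module.

Morphisms form a complex $\Hom_{\hbar}(F,F')$ of graded $\Lambda$-modules. For coherent objects on a smooth quotient stack, it specializes to $\Hom(F_0,F'_0)$ and $\Hom(F_1,F_1')$, and the levels of each cohomology group are bounded below. By Nakayama's lemma, a map between such complexes is an isomorphism if it is so at $\hbar=0$.

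\subsection{Hodge complexes}
Let $\HH(\X)$ be the category of \textit{Hodge complexes}. It is obtained from Saito's bounded derived category of real mixed Hodge modules~\cite{Sa} by extending coefficients to $\CC$, and adding direct summands and half Tate twists. On stacks it is defined by smooth descent, as in~\cite{Tu}. We use the same symbol for a Hodge complex and its Rees module. The following facts are in~\cite{Sa}, except for (H3), which is in~\cite{CD}.
\begin{enumerate}
\item[(H1)] The Rees functor $\HH(\X)\to\FD(\X)$ is t-exact, and its values are strict. It commutes with duality, external products, smooth or non-characteristic pull-backs, and projective push-forwards.
\item[(H2)] Let $V^{\bullet}$ be the $V$-filtration of a left Hodge module along a smooth divisor $t=0$, with $\partial_tt-\alpha$ nilpotent on $\gr_V^{\alpha}$. Each $\gr_V^\alpha$ is a Hodge module on the divisor. The maps $t\colon V^{\alpha}\to V^{\alpha+1}$ for $\alpha>0$ and $\partial_t\colon\gr_V^{\alpha+1}\to\gr_V^{\alpha}$ for $\alpha<0$ induce isomorphisms on $\gr^F$. The map $t\colon\gr^0_V\to\gr^1_V$ is a morphism of Hodge modules up to a twist.
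\item[(H3)] Along a smooth subvariety $t_1=\dots=t_r=0$, the Koszul complex
\[
V^{\alpha}\to(V^{\alpha+1})^{\oplus r}\to\cdots\to V^{\alpha+r}
\]
is filtered acyclic for $\alpha>0$. The Fourier transform lifts to an exact functor on monodromic Hodge modules, which changes the Hodge filtration only by a shift on each monodromic summand.
\item[(H4)] If $f$ is projective, $\mathcal L$ is $f$-ample and $N$ is a Hodge module, then $R^if_*(\gr^F\mathrm{DR}(N)\otimes\mathcal L)=0$ for $i>0$.
\end{enumerate}

For $F,F'\in\HH(\X)$ on a quotient stack, $\Hom(F_1,F_1')$ underlies a complex $\mathsf E(F,F')$ of mixed Hodge structures. Its cohomology groups $\mathsf E^i$ are finite-dimensional. Since this complex splits, there are evaluation morphisms $\mathsf E^i(F,F')\otimes F[-i]\to F'$ in $\HH(\X)$. There is also a natural map
\begin{equation}\label{eq:comp}
\mathrm{Rees}\,\mathsf E(F,F')\to\Hom_{\hbar}(F,F'),
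\end{equation}
which is an isomorphism at $\hbar=1$, but not in general at $\hbar=0$.

\subsection{Harder--Narasimhan strata and limit categories}
For a smooth stack $\X$, we write $\LL(\X):=\LL(\Omega_{\X})_{1/2}$. We identify it with $\LL(\Omega_\X)_{-1/2}$ when we pass from right to left D-modules. It is preserved by the smooth pull-back $f^{\Omega!}$ and the projective push-forward $f^{\Omega}_*$, see~\cite[Theorem~1.14]{PT}. By~\cite[Remark~7.9]{PT}, a choice of $\omega_C^{1/2}$ gives
\[
\LL(\Bun_G)\simeq\bigoplus_{\chi,\ w\text{ torsion}}\LL(\Hig_G(\chi))_w .
\]

Let $i\colon\sS\to\Bun_G$ be a Harder--Narasimhan stratum, with parabolic $P=G^{\lambda\geq0}$, Levi subgroup $M$, and center $q\colon\sS\to\Z=\Bun_M(\chi_M)^{\sst}$. We can write $\Z=Y/H$, with $H$ connected reductive and $Y$ smooth with a projective good quotient. Since $g\leq1$, we have the following.
\begin{itemize}
\item The map $q$ is a gerbe with unipotent band, whose Lie algebra $\mathfrak u$ has positive $\lambda$-weights. The normal bundle of $\sS$ has negative $\lambda$-weights.
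\item Every Higgs field preserves the Harder--Narasimhan reduction. So the strata of $\Hig_G$ are the preimages of those of $\Bun_G$.
\end{itemize}
Let $\U$ be a quasi-compact open union of strata in which $\sS$ is closed, and let $j\colon\U\setminus\sS\to\U$ be the inclusion. By~\cite[Proposition~8.23]{PT} and duality, the functor $\Upsilon=i_*^{\Omega}q^{\Omega!}$ is fully-faithful on $\LL(\Z)$, and
\begin{equation}\label{eq:sod}
\LL(\U)=\langle\Upsilon\LL(\Z),j_!\LL(\U\setminus\sS)\rangle=\langle j_*\LL(\U\setminus\sS),\Upsilon\LL(\Z)\rangle .
\end{equation}
The category $\LL(\Bun_G)$ is the union of the $\LL(\U)$ under the functors $j_!$.

Let $\HH_!\subset\HH(\Bun_G)$ consist of the $!$-extensions from quasi-compact open substacks. An object is \textit{nilpotent} if its characteristic variety consists of nilpotent Higgs bundles. Every object of $\HH_!$ is a finite extension of objects $\Delta_{\Z}(A):=i_!q^!A$ with $A\in\HH(\Z)$.

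\subsection{The de Rham equivalence}
Let $\LS$ be the stack of de Rham $\LG$-local systems. The vacuum Poincar\'e sheaf is the $!$-push-forward to $\Bun_G$ of the exponential D-module on $\Bun_N^{\omega}$. Here $N$ is a maximal unipotent subgroup. The map to $\Bun_G$ factors through $\Bun_N^{\omega}/T$, so we may first push the exponential forward along $\mathbb A^r\to\mathbb A^r/T$, where $r$ is the semisimple rank. The result is the Fourier transform of a monodromic Hodge complex. Therefore the Poincar\'e sheaf underlies an object $\Po\in\HH_!$.

\begin{thm}\label{thm:dR}
\emph{(i) (\cite{GLC1,GLC5})} The Hecke action extends uniquely to an action of $\QCoh(\LS)$ on $\mathrm{D\text{-}mod}(\Bun_G)$. The right adjoint $\Psi_1$ of the action on $\Po_1$ lifts to a linear equivalence $\mathrm{D\text{-}mod}(\Bun_G)\simeq\IndCoh_{\mathcal N}(\LS)$, which sends $\Po_1$ to $\OO$. It exchanges connected components and central characters by $(\chi,w)\mapsto(w,-\chi)$.

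\emph{(ii) (\cite[Section~14.5]{AGKRRV})} A D-module which is supported, for this action, on local systems with finitely many semisimplifications has nilpotent characteristic variety.
\end{thm}

The overall sign in (i) depends on a normalization by the Chevalley involution, which we fix as stated. We prove the following consequence in Subsection~\ref{subsec:ren}.

\begin{prop}\label{prop:ren}
On the D-modules underlying objects of $\HH_!$, the functor $\Psi_1$ is fully-faithful with values in $\Coh(\LS)$. There is $F\in\HH_!$ such that the singular support of $\Psi_1(F_1)$ is all of $\Omega_{\LS}[-1]$.
\end{prop}

\subsection{Countable objects}
We call an ind-object \textit{countable} if it is the colimit of a sequence of compact objects. A non-zero countable object of $\QCoh$ on a derived scheme of finite type has a non-zero fiber at some closed point. Indeed, it is defined over a countable subfield of $\CC$. It has a non-zero fiber at some point over that subfield, and the residue field of that point embeds in $\CC$.

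\section{Hodge complexes and limit categories}\label{sec:limit}
In this section, we show that Hodge complexes give objects of limit categories, and that they give enough of them.

\subsection{Weight estimates}
\begin{lemma}\label{lem:wt}
Let $\Gm$ act on a smooth affine scheme $Y$ with homogeneous \'etale coordinates $t_i$. Let $\xi_i$ be the symbol of $\partial_{t_i}$, and let $a_i$ be its weight. Let $N$ be a left Hodge module on $Y/\Gm$. Then the Koszul complex of $N_0$ with respect to all $t_i,\xi_i$ with $a_i\neq0$ has weights in $\sum_i[0,1]\cdot a_i$.

If moreover all $a_i\leq0$, and some $t_i$ with $a_i<0$ acts invertibly on $N_1$, then these weights are negative.
\end{lemma}
\begin{proof}
Consider Hodge modules whose filtered D-module is weakly $\Gm$-equivariant. We say that such a module has \textit{twist} $c$ if $\mathrm{wt}+\sum_i a_it_i\partial_{t_i}-c$ is locally nilpotent on it. Thus $N$ has twist zero.

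Take a module of twist $c$, and suppose that $a_1\neq0$. Its Koszul complex for $t_1,\xi_1$ is filtered by the subcomplexes
\[
\gr^F\bigl(V^{\alpha}\to V^{\alpha-1}\oplus V^{\alpha+1}\to V^{\alpha}\bigr).
\]
By (H2), this subcomplex is acyclic for $\alpha>1$, and the graded piece of index $\alpha$ is acyclic for $\alpha<0$. So only finitely many pieces remain, all with $\alpha\in[0,1]$. If we include the weights of the Koszul generators, the four terms of such a piece come from Hodge modules of twist $c+(1-\alpha)a_1$ on $\{t_1=0\}$. By iterating we reach the fixed locus, where a module of twist $c$ has pure weight $c$. This proves the first statement.

For the second statement, we start with the invertible coordinate. Then $t_1\colon\gr_V^0\to\gr_V^1$ is an isomorphism of Hodge modules, so the piece with $\alpha=1$ is acyclic.
\end{proof}

\begin{prop}\label{prop:inL}
\emph{(i)} If $\X$ is a smooth quotient stack and $F\in\HH(\X)$, then $F_0\in\LL(\X)$.

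\emph{(ii)} In the setting of~\eqref{eq:sod}, let $D$ be a smooth variety. For $F\in\HH((\U\setminus\sS)\times D)$ and $B\in\LL(\Z\times D)$, we have
\[
\Hom(\Upsilon B,(j_*F)_0)=0=\Hom((j_!F)_0,\Upsilon B).
\]
In particular, $F_0\in\LL(\Bun_G)$ for $F\in\HH_!$, and $\Delta_{\Z}(A)_0=j_!\Upsilon(A_0)$.
\end{prop}
\begin{proof}
The interval in Lemma~\ref{lem:wt} is $[c_1(T_Y^{<0}),c_1(T_Y^{>0})]$. So (i) follows from~\cite[Lemma~3.17]{PT}.

By duality, it is enough to prove the first vanishing in (ii). Near a point of $\Z\times D$, there is a smooth chart $Y/\Gm$ for $\lambda$ in which the stratum is the fixed locus and the normal weights are negative, see~\cite{AHR}. On this chart, the \v{C}ech resolution expresses $j_*F$ as a finite extension of shifts of Hodge modules on which some normal coordinate is invertible. So the Koszul complex of $(j_*F)_0$ in the normal variables $t_i,\xi_i$ has negative weights.

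The object $i^{\Omega!}(j_*F)_0$ is the Koszul complex in the $t_i$ alone. Since the $\xi_i$ have negative weights, it also has negative weights by Nakayama's lemma. The right adjoint of $q^{\Omega!}$ only adds symmetric and exterior powers of $\mathfrak u^{\vee}$, whose weights are negative. As $B$ has weight zero, the vanishing follows. The last statement follows from~\eqref{eq:sod}.
\end{proof}

\subsection{An auxiliary projective variety}
\begin{lemma}\label{lem:Pi}
Let a connected reductive group $H$ act on a smooth variety $Y$ with a quasi-projective good quotient, and let $c>0$. There is a product $\Pi$ of flag varieties, with an $H$-action, an ample linearization and an invariant open subset $\Pi^{\circ}$, such that:
\begin{enumerate}
\item the points of $\Pi^{\circ}$ are stable with trivial stabilizers, and $\Pi\setminus\Pi^\circ$ has codimension at least $c$;
\item on $Y\times\Pi$ and on its cotangent bundle, all semistable points are stable.
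\end{enumerate}
\end{lemma}
\begin{proof}
We embed $H$ in $\mathrm{SL}_m$ so that it contains no non-trivial scalars. We take $\Pi=\mathbb P(\mathrm{Mat}_{m\times m'})\times H/B_H$ with $m'\gg0$, and let $\Pi^{\circ}$ be the locus where the matrix has rank $m$. We use the linearization $\OO(1)\boxtimes\OO(\varepsilon)$ for a small regular dominant rational weight $\varepsilon$. Then (1) holds.

If (2) fails, a non-trivial subtorus of the maximal torus fixes a point and acts trivially on the fiber of the linearization there. Only finitely many stabilizer subtori and fixed components occur, and each of them confines $\varepsilon$ to a proper affine subspace. So (2) holds for generic $\varepsilon$.
\end{proof}

\subsection{Detection by Hodge complexes}
\begin{prop}\label{prop:detect}
Let $\X=Y/H$ be as in Lemma~\ref{lem:Pi}. Let $\K\in\IndL(\X)$ be countable, and suppose that $\Hom(F_0,\K)=0$ for all $F\in\HH(\X)$. Then $\K=0$.
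\end{prop}
\begin{proof}
We may assume that $Y$ is connected. Let $H_0\subset H$ be the largest central torus which acts trivially on $Y$. We argue by induction on the dimension of $\overline H=H/H_0$.

We use the Koszul equivalence with matrix factorizations on $(\Omega_Y\times\mathfrak h)/H$. By~\cite[Proposition~3.14]{PT}, the limit condition says that, for each cocharacter $\lambda$, the $\lambda$-weights on each component of the fixed locus lie in a certain closed interval. We call the two extreme weight components the \textit{end components}.

\step{1}{The end components of $\K$ vanish if $\lambda$ is non-trivial in $\overline H$.}
Consider the parabolic induction along $\X^{\lambda}\leftarrow\X^{\lambda\geq0}\to\X$. It is a smooth pull-back followed by a projective push-forward, so it preserves limit categories and Hodge complexes. Its right adjoint takes an end component, up to a twist. Indeed, the functions on the attracting fibers and the cohomology of the unipotent radical shift $\lambda$-weights in one direction only.

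An end component of an object of $\LL(\X)$ lies in $\LL(\X^{\lambda})$ after this twist. To check the condition for a cocharacter $\lambda'$ of $H^{\lambda}$, we apply the condition on $\X$ to $a\lambda+\lambda'$ with $|a|\gg0$. So the end component of $\K$ is a countable object of $\IndL(\X^{\lambda})$ which is right orthogonal to all Hodge complexes. It is zero by induction. For the other end we use $-\lambda$.

\step{2}{Restriction to a stable locus.}
We apply Lemma~\ref{lem:Pi} to $\overline H$, and set
\[
\widetilde Y=Y\times\Pi,\qquad f\colon\widetilde{\X}=\widetilde Y/H\to\X,\qquad\widetilde{\K}=f^{\Omega!}\K .
\]
By adjunction, $\widetilde{\K}$ is right orthogonal to all Hodge complexes. It is the external product of $\K$ with a line bundle on the zero section of $\Omega_{\Pi}$. So its end components are twisted pull-backs of those of $\K$, and they vanish.

Let $\mathcal W\subset\Omega_{\widetilde\X}$ be the semistable locus, and consider the Kempf--Ness stratification of $\Omega_{\widetilde Y}\times\mathfrak h$. A critical point of the potential is semistable exactly when it lies over $\mathcal W$, because the stabilizer of an unstable point lies in its Kempf parabolic. By the weight estimate in the window theorem~\cite{HL}, the local cohomology along a stratum of the morphisms between two objects of the limit category is the complex of morphisms between their end components on the center. Therefore
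\begin{equation}\label{eq:quant}
\Hom(B,\widetilde{\K})=\Hom(B|_{\mathcal W},\widetilde{\K}|_{\mathcal W}),\qquad B\in\LL(\widetilde{\X}).
\end{equation}

\step{3}{Objects supported at one point of $\mathcal W$.}
Let $Q\in\HH(\widetilde Y\times\widetilde{\X})$ be the $!$-push-forward of the constant sheaf along the graph $\widetilde Y\times BH_0\to\widetilde Y\times\widetilde{\X}$. For a closed point $p\in\Omega_{\widetilde Y}$, let $Q_p$ be the derived fiber of $Q_0$ at $p$. It lies in $\LL(\widetilde{\X})$ by Proposition~\ref{prop:inL}.

We claim that $\Hom(Q_p,\widetilde{\K})=0$. By (H2), the restriction of the associated graded of a Hodge module to $t=0$ has an exhaustive filtration with pieces $\gr^F(\gr_V^{\alpha}\to\gr_V^{\alpha+1})$, $\alpha\leq0$. We apply this to coordinates of $\widetilde Y$ at the base point of $p$. It shows that the restriction of $Q_0$ to the cotangent fiber through $p$, pushed forward to $\Omega_{\widetilde\X}$, is built from Hodge complexes by cones and colimits. The object $Q_p$ is an iterated cone of endomorphisms of it, so the claim follows.

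Now let $p$ lie over $Y\times\Pi^{\circ}$ and in the zero fiber of the moment map. On $\widetilde Y\times\widetilde Y$, the complex $Q$ is the $!$-push-forward of the constant sheaf on the graph of the action in $\overline H\times\widetilde Y\times\widetilde Y$. We embed $\overline H$ as a closed subvariety of a vector space. For a push-forward along a vector space, the characteristic variety lies in the closure of the projection of the original one, see~\cite[Theorem~1.16]{GS}. So the support of $Q_0$ lies in the closure of
\[
\{(p',-hp'):p'\in\Omega_{\widetilde Y},\ h\in\overline H\}.
\]
Since $\overline H$ acts properly on the stable locus, $Q_p|_{\mathcal W}$ is supported at the image of $-p$. Over $Y\times\Pi^{\circ}$ the graph is a closed immersion. So $Q_p|_{\mathcal W}$ is non-zero and is pushed forward from the classical truncation of $\mathcal W$, which near this point is an $H_0$-gerbe over a smooth scheme. Hence $Q_p|_{\mathcal W}$ generates the skyscraper sheaf at this point.

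\step{4}{Conclusion.}
Let $\iota\colon\Omega_{Y/\overline H}\times_{Y/\overline H}\X\to\Omega_{\X}$ be the natural nilpotent closed immersion, and use the same symbol for $\widetilde\X$. Over $\mathcal W$ its source is the smooth classical truncation. There $\iota^!\widetilde{\K}$ is the external product of a line bundle on $\Pi$ with the image $\K'$ of $\iota^!\K$ in $\QCoh$.

By~\eqref{eq:quant} and Step~3, its fibers vanish at all closed points over $Y\times\Pi^{\circ}$. As $\K'$ is countable, $\K'=0$. Since $\iota^!$ is conservative, we get $\widetilde{\K}|_{\mathcal W}=0$, and then $\widetilde{\K}=0$ by~\eqref{eq:quant}. Finally, the constant sheaf is a summand of $f_*\CC$. So a shift of $\K$ is a summand of $f_*^{\Omega}\widetilde{\K}$ by the projection formula~\cite[Lemma~5.4]{PT}, and $\K=0$.
\end{proof}

\section{Morphisms out of nilpotent Hodge complexes}\label{sec:strict}
In this section, we prove the following degeneration theorem.

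\begin{thm}\label{thm:strict}
If $F,F'\in\HH_!$ and $F$ is nilpotent, then~\eqref{eq:comp} is an isomorphism. In particular, $\Hom_{\hbar}(F,F')$ is strict.
\end{thm}

\subsection{Filtered de Rham cohomology}
We write $\Gamma_{\hbar}(\X,Q)=\Hom_{\hbar}(\CC_{\X},Q)$.

\begin{lemma}\label{lem:proper}
Let $\X=Y/H$ be as in Lemma~\ref{lem:Pi}. If the support of $Q\in\HH(\X)$ has projective image in $Y\git H$, then $\Gamma_{\hbar}(\X,Q)$ is strict.
\end{lemma}
\begin{proof}
Let $\widetilde Q$ be the $*$-pull-back of $Q$ to $\widetilde{\X}=(Y\times\Pi)/H$. Then $\Gamma_{\hbar}(\X,Q)$ is a summand of $\Gamma_{\hbar}(\widetilde{\X},\widetilde Q)$. The latter is computed by de Rham complexes on the schemes $H^k\times Y\times\Pi$. Their terms are external products of quasi-coherent sheaves with vector bundles on $\Pi$, and their degrees are bounded below independently of $c$. The unstable locus lies over $\Pi\setminus\Pi^{\circ}$. So in any fixed degree, and for $c\gg0$, restriction to $\widetilde{\X}^{\sst}$ does not change the cohomology.

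The stack $\widetilde{\X}^{\sst}$ is a smooth separated Deligne--Mumford stack, and $\widetilde Q$ has proper support on it. We choose a generically finite projective surjection $\pi$ onto it from a smooth quasi-projective scheme. By the trace map, $\widetilde Q$ is a summand of $\pi_*\pi^*\widetilde Q$. The lemma now follows from (H1), applied to $\pi^*\widetilde Q$.
\end{proof}

\subsection{The semistable case}
\begin{prop}\label{prop:ss}
Let $\Z=\Bun_M(\chi_M)^{\sst}$ and $A,A'\in\HH(\Z)$, with $A$ nilpotent. Then~\eqref{eq:comp} is an isomorphism for $(A,A')$.
\end{prop}
\begin{proof}
We first show that $\Hom_{\hbar}(A,A')$ is strict. We write $\Z=Y/H$. Up to a shift, this complex is $\Hom_{\hbar}(\delta_{\Delta},N)$ on $(Y\times Y)/H$, where $N=\mathbb DA\boxtimes A'$ and $\delta_\Delta$ is the constant sheaf on the diagonal. Locally, it is the de Rham complex along $Y$ of the Koszul complex of $N$ for the equations of the diagonal.

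We filter it by the $V$-filtration of $N$ along the diagonal. This filtration is exhaustive and discrete, and by (H3) its steps of index $\alpha>0$ are acyclic. The direct sum of the graded pieces is $\Hom_{\hbar}(\delta_0,\mathrm{Sp}\,N)$, where $\mathrm{Sp}\,N$ is the specialization to $T_Y/H$ and $\delta_0$ is the constant sheaf on the zero section. By (H3) again, up to a shift of levels on each piece, this sum is
\[
\Gamma_{\hbar}(\Omega_Y/H,\mu N),\qquad\mu N:=\mathrm{Fourier}(\mathrm{Sp}\,N).
\]

The support of $\mu N$ lies in the characteristic variety of $A$, see~\cite[Section~5.4]{KS}. Since $g\leq1$, a polystable nilpotent Higgs bundle has zero Higgs field. So the image of this support in $\Omega_Y\git H$ lies in the projective variety $Y\git H$. By Lemma~\ref{lem:proper}, every graded piece is strict. The pieces with $\alpha\neq0$ vanish at $\hbar=1$, because the Euler operator is both invertible and null-homotopic on them. So they vanish, and $\Hom_{\hbar}(A,A')$ is the strict piece with $\alpha=0$.

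To prove that~\eqref{eq:comp} is an isomorphism, we may assume that $A$ is a simple Hodge module. Then $H^0\Hom_{\hbar}(A,A)$ is a graded subalgebra of $\Lambda[\hbar^{-1}]$ with levels bounded below, so it equals $\Lambda$. Let $A''$ be the cone of the evaluation $\mathsf E^i(A,A')\otimes A[-i]\to A'$. We obtain the exact sequence
\[
\mathrm{Rees}\,\mathsf E^i(A,A')\to H^i\Hom_{\hbar}(A,A')\to H^i\Hom_{\hbar}(A,A'').
\]
All the terms are torsion-free, and the first map is an isomorphism at $\hbar=1$. Hence it is an isomorphism.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:strict}}
\begin{proof}
We write $F$ as a finite extension of objects $\Delta_{\Z}(A)$. By Proposition~\ref{prop:inL}, this filtration induces the semiorthogonal decomposition of $F_0$. The functions of positive degree on the Hitchin base act nilpotently on $F_0$, hence on its components. So each $A$ is nilpotent, and we may assume that $F=\Delta_{\Z}(A)$.

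We define $A'\in\HH(\Z)$ by $q^!A'=i^!F'$. Then $\mathsf E(F,F')=\mathsf E(A,A')$. The natural map $\Hom_{\hbar}(A,A')\to\Hom_{\hbar}(F,F')$ is an isomorphism at $\hbar=0$, by Proposition~\ref{prop:inL}~(ii) and because $\Upsilon$ is fully-faithful. Therefore it is an isomorphism, and we conclude by Proposition~\ref{prop:ss}.
\end{proof}

We will use the theorem together with the following construction.

\begin{lemma}\label{lem:tel}
Let $F\in\HH_!$, and let $\{N_a\}$ be a countable family of nilpotent objects of $\HH_!$. There is a direct system of distinguished triangles $Q^k\to F\to F^k$ in $\HH_!$, for $k\geq0$, such that:
\begin{enumerate}
\item each $Q^k$ is a finite extension of shifts of the $N_a$ tensored with mixed Hodge structures;
\item $\operatorname{colim}_k\Hom_{\hbar}(N_a,F^k)=0$ for all $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
We list the pairs $(a,i)$ so that each occurs infinitely often. We set $F^0=F$. For the $k$-th pair, we let $F^{k+1}$ be the cone of $\mathsf E^i(N_a,F^k)\otimes N_a[-i]\to F^k$. By Theorem~\ref{thm:strict}, this kills $H^i\Hom_{\hbar}(N_a,F^k)$.
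\end{proof}

\section{Hecke operators and the spectral action}\label{sec:hecke}
Let $\M\to\Spec\Lambda$ be the derived stack of $\LG$-bundles with $\hbar$-connection whose underlying bundle is semistable of torsion degree. Its fiber at $\hbar=0$ is $\M_0$. Its fiber at $\hbar=1$ is $\LS$, because for $g\leq1$ a connection preserves the Harder--Narasimhan reduction. All sheaves on $\M$ are graded by the level. In this section, we construct an action of $\Perf(\M)$ on a category of filtered D-modules containing $\HH_!$.

\subsection{Filtered Hecke functors}
Hecke stacks are singular, so we first consider a scheme $X$ embedded in a smooth scheme $Y$ with ideal $J$. The pull-back of $X_{\Hod}\to Y_{\Hod}$ to $Y\times\Aff$ is the completion along $X\times\Aff$ of the deformation to the normal bundle, see~\cite[Chapter~9]{GR}. So the push-forward $\FD(X)\to\FD(Y)$ is t-exact and conservative. It identifies the torsion-free objects of the heart with the Rees modules on which $J/\hbar$ acts, and acts locally nilpotently. A Hodge module supported on $X$ is such an object, since $J\cdot F_p\subset F_{p-1}$.

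For a finite set $I$, the Satake kernels on the Hecke stack over $\Bun_G\times C^I$ are direct sums of intersection complexes. We regard them as Hodge modules. We normalize them by half Tate twists, so that all the morphisms between them are morphisms of Hodge modules. They are direct images from the iterated Hecke stacks, where they are locally external products with the constant sheaf on $C^I$. So the pull-backs which occur in convolution and fusion are non-characteristic, and by (H1) the Rees functor respects both operations. All these objects lie in a fixed shift of the heart, so there is no higher coherence to check. By pull-back and push-forward, we obtain compatible actions of $\Rep(\LG)^{\otimes I}$ on $\FD(\Bun_G\times C^I)$.

For $F\in\HH(\Bun_G)$, each Hecke transform of $F$ is a Hodge complex on $\Bun_G\times C^I$. By the same local description, its characteristic variety contains no non-zero covector pulled back from $C^I$.

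As in~\cite[Section~8]{AGKRRV}, these actions amount to an action $*$ on $\FD(\Bun_G)$ of the universal $\Lambda$-linear symmetric monoidal category $\mathcal R$ equipped with a symmetric monoidal functor
\[
\Rep(\LG)\to\mathcal R\otimes\FD(C),\qquad V\mapsto\mathcal E_V .
\]
The universal $\hbar$-connection gives a functor $\mathcal R\to\QCoh(\M)$. For a line bundle $L$ on $C$, we set
\[
W_{V,L}:=\Gamma(C,\mathcal E_V\otimes L)\in\mathcal R,
\]
where we take the cohomology of the underlying $\OO$-module. If $L$ is ample, its image on $\M$ is a vector bundle of rank $n_{V,L}:=\dim V\cdot\chi(L)$.

\subsection{The vanishing theorem}
\begin{prop}\label{prop:vanish}
For $F\in\HH(\Bun_G)$ and $L$ ample, we have
\[
\bigl(\wedge^{n_{V,L}+1}W_{V,L}\bigr)*F=0 .
\]
\end{prop}
\begin{proof}
Let $Y$ be a smooth affine scheme with trivial tangent bundle, and let $N$ be a right Hodge module on $Y\times C^m$. We claim that $H^{>0}(\gr^F_pN\otimes\mathcal L)=0$ for all ample line bundles $\mathcal L$ on $C^m$. For abelian varieties this argument is in~\cite{PS}. The complex $\gr^F_p\mathrm{DR}(N)$ ends with $\gr^F_pN$ in degree zero, and its other terms are $\gr^F_{p-k}N\otimes\wedge^kT_{Y\times C^m}$. Since $g\leq1$, these exterior powers are direct sums of nef line bundles. So the claim follows from (H4) by induction on $p$.

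Now $W_{V,L}^{\otimes m}*F$ is the $\OO$-module push-forward along $C^m$ of a right Hodge complex twisted by the ample line bundle $(L\otimes\omega_C^{-1})^{\boxtimes m}$. By the claim it is strict, and so is its summand $(\wedge^mW_{V,L})*F$. For $m>n_{V,L}$, this summand vanishes at $\hbar=1$ by Theorem~\ref{thm:dR}. Hence it is zero.
\end{proof}

We use the following lemma, whose proof is given in Subsection~\ref{subsec:tannaka}.

\begin{lemma}\label{lem:tannaka}
Let $\T$ be the quotient of $\mathcal R$ by the ideal generated by the objects $\wedge^{n_{V,L}+1}W_{V,L}$ with $L$ ample. Then $\mathcal R\to\T$ factors through a symmetric monoidal functor $\QCoh(\M)\to\T$. Moreover, $\Perf(\M)$ is generated by level shifts of tensor products of the $W_{V,L}$ and their duals.
\end{lemma}

Therefore $W*F$ is defined for $W\in\Perf(\M)$ and $F\in\HH_!$. Let $\cC\subset\FD(\Bun_G)$ be the subcategory generated by these objects.

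\begin{prop}\label{prop:action}
The category $\cC$ is a $\Perf(\M)$-module. Its objects $F$ are coherent and satisfy $F_0\in\LL(\Bun_G)$. For $F,F'\in\cC$, each $H^i\Hom_{\hbar}(F,F')$ is finite-dimensional in each level, and its levels are bounded below.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:tannaka} and Serre duality on $C$, the category $\cC$ is generated by $\OO$-module push-forwards along $C^m$ of objects $Q\otimes\mathcal L$. Here $Q$ is a Hecke transform of an object of $\HH_!$, and $\mathcal L$ is a line bundle on $C^m$.

The support of $Q_0$ is conical, and contains no non-zero covector pulled back from $C^m$. So it is finite over $\Hig_G\times C^m$, and the push-forward is coherent. It satisfies the weight conditions because $Q_0$ does. Moreover $Q$ is a $!$-extension from some $\U\times C^m$. By Proposition~\ref{prop:inL}~(ii) with $D=C^m$ and adjunction, the push-forward is left orthogonal to the image of $\Upsilon$ for each stratum outside $\U$. So it lies in $j_!\LL(\U)$.

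It follows that $\Hom_{\hbar}(F,F')$ can be computed on a quasi-compact open substack. By~\eqref{eq:sod}, its fiber at $\hbar=0$ is a finite extension of complexes of morphisms between graded coherent complexes on stacks $\Omega_{\Z}$. Each of these has the required finiteness, since $\Z$ has a projective good moduli space. The last statement follows by induction on the level.
\end{proof}

\subsection{Hodge operators}
We fix $x\in C$, and write $V_x$ for the fiber of $\mathcal E_V$ at $x$. A \textit{Hodge operator} is an object of $\Perf(\M)$ obtained by tensor products, Schur functors and shifts from the $V_x$ and the objects
\[
\Gamma(C_{\Hod},\mathcal E_V\otimes\mathbb V),
\]
where $\mathbb V$ is a complex variation of mixed Hodge structure on $C$. A Hodge operator acts by a summand of a projective push-forward of a Hodge complex, so it preserves $\HH_!$. The class of Hodge operators is closed under duals by Poincar\'e duality.

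\section{The filtered Langlands functor}\label{sec:functor}
For $F,F'\in\cC$, let $\sHom(F,F')\in\QCoh(\M)$ be the object which represents the functor $W\mapsto\Hom(W*F,F')$ on $\Perf(\M)$. We define the $\Perf(\M)$-linear functor
\[
\Psi:=\sHom(\Po,-)\colon\cC\to\QCoh(\M).
\]
At $\hbar=1$ it is the functor $\Psi_1$. In this section, we show that it is fully-faithful with values in $\Coh(\M)$.

\subsection{Local structure of the spectral side}
We fix a faithful representation $\LG\subset\GL(V)$ of dimension $n$, and an invariant decomposition $\mathfrak{gl}(V)={}^L\mathfrak g\oplus\mathfrak m$.

Suppose that $g=1$, and let $\widehat C=\mathrm{Pic}^0(C)$. The Fourier--Mukai transform identifies semistable bundles of rank $n$ and degree zero with sheaves of length $n$ on $\widehat C$. Taking the support gives a map $\M\to\Div:=\Sym^n\widehat C$. For an affine open $\widehat C^{\circ}\subset\widehat C$, let $\M^{\circ}$ be the preimage of $\Sym^n\widehat C^{\circ}$. We call it a \textit{chart}. If $g=0$, we let $\Div$ be a point and $\M^{\circ}=\M$.

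In both cases, a framing at $x$ gives a presentation
\[
\M^{\circ}=\Spec A/\LG .
\]
Here $A$ is a quasi-smooth dg-algebra with non-negative levels. We set $R=H^0(A)^{\LG}$. Its part $R_0$ of level zero is finite over the corresponding open subset of $\Div$. A polystable bundle $E$ of torsion degree has a flat unitary connection $\nabla_E$, see~\cite{Ra}. So it defines a section $\sigma_E\colon\Aff\to\M$, $\hbar\mapsto(E,\hbar\nabla_E)$.

\begin{lemma}\label{lem:triv}
Let $A'=A/\hbar$, and let $E$ be a polystable bundle in the chart. There is a graded equivariant isomorphism $A\simeq A'[\hbar]$ under which $\sigma_E$ is the constant section $(E,0)$. In particular, $\OO_{\M}$ is strict.
\end{lemma}
\begin{proof}
It is enough to find a relative connection $\nabla_0$ on the universal $\LG$-bundle over the chart which equals $\nabla_E$ at $E$. Then $\nabla\mapsto\nabla-\hbar\nabla_0$ gives the isomorphism. For $g=0$ we take the trivial connection.

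For $g=1$, the Poincar\'e bundle on $C\times\widehat C^{\circ}$ has a relative connection, since $\widehat C^\circ$ is affine. We may take it to be unitary at any finite set of points. By the Fourier--Mukai transform, it induces a relative connection on $\mathcal E_V$. We project this connection to ${}^L\mathfrak g$ along $\mathfrak m$.
\end{proof}

For $g=1$ and a finite subset $\Sigma\subset\widehat C$, we set $\Div_{\Sigma}=\Sym^n\Sigma$. Let $\M_{\Sigma}\subset\M$ be the closed substack where all Jordan--H\"older factors of $\mathcal E_V$ are of the form $(L,\hbar\nabla_L)$ with $L\in\Sigma$. For $g=0$, we set $\Div_\Sigma=\Div$ and $\M_{\Sigma}=\M$.

\begin{lemma}\label{lem:K}
There is a Hodge operator $K_{\Sigma}$ with support $\M_{\Sigma}$. For $F\in\HH_!$, the object $K_{\Sigma}*F$ is nilpotent.
\end{lemma}
\begin{proof}
For $g=0$ we take $\OO$. Let $g=1$. A finite-dimensional nilpotent $\CC[a,b]$-module defines an $\hbar$-connection $(\bar\partial+b\,d\bar z,\hbar\partial+a\,dz)$. For each value of $\hbar$, this identifies such modules with the iterated extensions of the trivial $\hbar$-connection, compatibly with Ext groups. The module $\mathbb U=\CC[a,b]/(a^n,b^n)$, with $a,b$ of Hodge types $(-1,0),(0,-1)$, gives a complex variation of mixed Hodge structure. We consider
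\[
K'=\bigoplus_{L\in\Sigma}\Gamma(C_{\Hod},\mathcal E_V\otimes(L\otimes\mathbb U)^{\vee}).
\]

At a point of $\M$, let $d\leq n$ be the number of Jordan--H\"older factors of the form $(L,\hbar\nabla_L)$ with $L\in\Sigma$. The elements $a^n$ and $b^n$ act by zero on a nilpotent module of dimension at most $n$. So the even and odd cohomology of the fiber of $K'$ both have dimension $2d$. The Schur functor of the square partition of side $2n$ is non-zero on such a super vector space exactly when $d=n$. We let $K_{\Sigma}$ be this Schur functor of $K'$. The last statement follows from Theorem~\ref{thm:dR}~(ii).
\end{proof}

\subsection{Nakayama's lemma}\label{subsec:nak}
We call $\G\in\QCoh(\M)$ \textit{tame} if, for all $W\in\Perf(\M)$, each $H^i(\M,\G\otimes W)$ is finite-dimensional in each level and has levels bounded below. Complexes with coherent cohomology sheaves are tame. So is $\sHom(F,F')$, by Proposition~\ref{prop:action}.

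Let $\G$ be tame, and consider a chart containing $\M_{\Sigma}$. We embed $\Div$ in a projective space and use the Beilinson resolution. It shows that each $\LG$-isotypic component $N$ of the $H^0(A)$-module $\mathcal H^i(\G)$ is finite over $R_0$ in each level, with levels bounded below.

Let $I\subset R$ be the ideal of $\M_{\Sigma}$. It is homogeneous, and its part of level zero cuts out the preimage of $\Div_{\Sigma}$. So we have the following.
\begin{enumerate}
\item[(N1)] The derived $I$-adic completion of $N$ is its completion along $\Div_{\Sigma}$, taken level by level. This operation is exact. So $\G$ is zero, or strict, if this holds for all these completions and all $\Sigma$.
\item[(N2)] If $N=fN$ after localizing at $\Div_\Sigma$, for a homogeneous $f\in I$, then this localization is zero.
\end{enumerate}
Let $\Gamma_{\Sigma}\OO$ be the local cohomology along $\M_{\Sigma}$. The completions in (N1) are the cohomology groups of $\Hom_\hbar(\Gamma_{\Sigma}\OO\otimes V'_x,\G)$, for irreducible representations $V'$. The objects $K_{\Sigma}\otimes V'_x$ and their level shifts generate the category of complexes supported on $\M_{\Sigma}$.

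\begin{prop}\label{prop:innerstrict}
For $F,F'\in\HH_!$, the complex $\sHom(F,F')$ is strict. In particular, $\Psi(F')$ is strict.
\end{prop}
\begin{proof}
We may replace $F$ by $V'_x*F$. So by (N1), it is enough to show that $\Hom_{\hbar}(\Gamma_{\Sigma}\OO*F,F')$ is strict, where we work in the ind-completion of $\cC$.

We apply Lemma~\ref{lem:tel} to the nilpotent objects $(K_{\Sigma}\otimes V'_x)*F$. Both $\operatorname{colim}Q^k$ and $\Gamma_{\Sigma}\OO*F$ are the projection of $F$ to the subcategory which they generate. So our complex is $\lim_k\Hom_{\hbar}(Q^k,F')$. By Theorem~\ref{thm:strict}, the cohomology groups in this system are torsion-free and finite-dimensional in each level. Hence there is no $\lim^1$ term, and the limit is strict.
\end{proof}

\subsection{Whittaker normalization}
\begin{prop}\label{prop:whit}
The unit map $\OO_{\M}\to\mathcal A:=\Psi(\Po)$ is an isomorphism.
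\end{prop}
\begin{proof}
The object $\mathcal A$ is an algebra, and the unit map is an isomorphism at $\hbar=1$.

\step{1}{For each section $\sigma=\sigma_E$, the complex $\sigma^*\mathcal A$ is strict.}
Let $V_{\sigma}$ be the unitary local system associated with $E$ and $V$. We set
\[
\mathcal H=\Spec_{\M}\Sym\bigl(\Gamma(C_{\Hod},V_{\sigma}^{\vee}\otimes\mathcal E_V)^{\vee}\bigr).
\]
This stack classifies horizontal maps $V_{\sigma}\to\mathcal E_V$. Each symmetric power is a Hodge operator. So by Proposition~\ref{prop:innerstrict} and the linearity of $\Psi$, the pull-back of $\mathcal A$ to $\mathcal H$ is strict.

The open substack of isomorphisms in $\mathcal H$ is the space of horizontal sections of $E\times^{\LG}(\GL(V)/\LG)$. The map $\mathfrak m\to\GL(V)/\LG$ given by $u\mapsto1+u$ is defined and \'etale on an invariant affine neighborhood $\mathfrak m^{\circ}$ of zero. So the space $\mathcal H'$ of horizontal sections of $E\times^{\LG}\mathfrak m^{\circ}$ is \'etale over $\mathcal H$, and the pull-back of $\mathcal A$ to $\mathcal H'$ is strict.

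A point $u$ of $\mathcal H'$ gives a horizontal automorphism $1+u$ of $V_{\sigma}$, which carries $E$ to the $\LG$-reduction defined by $u$. Therefore $\mathcal H'\to\M$ factors as $\mathcal H'\to\Aff\stackrel{\sigma}{\to}\M$. The first map is affine and has the zero section. So $\sigma^*\mathcal A$ is a summand of the strict complex $\sigma^*\mathcal A\otimes_{\Lambda}\OO(\mathcal H')$.

It follows that $\sigma^*\mathcal A$ is a graded subalgebra of $\Lambda[\hbar^{-1}]$ containing $\Lambda$. So it is $\Lambda$ or $\Lambda[\hbar^{-1}]$.

\step{2}{Conclusion.}
Both $\OO$ and $\mathcal A$ are strict. So the cone $\G$ of the unit map is bounded, and on a chart
\[
\mathcal H^i(\G)\subset H^i(A)[\hbar^{-1}]/H^i(A).
\]
Suppose that $\G\neq0$ on this chart, and let $N=\mathcal H^i(\G)$ be its top cohomology. The kernel of $\hbar$ on $N$ is a non-zero graded equivariant coherent sheaf on $\Spec A'$. So its support contains a point $(E,0)$ with $E$ polystable.

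We apply Lemma~\ref{lem:triv} to this $E$. As an $H^0(A')$-module, $N$ embeds in a direct sum of copies of $H^i(A')$. By Krull's intersection theorem, the fiber of $N$ at $(E,0)$ is non-zero. This fiber is $H^i(\sigma_E^*\G)$, so by Step~1 it is $\Lambda[\hbar^{-1}]/\Lambda$, with the trivial action of the stabilizer. Since the orbit of $(E,0)$ is closed, $N^{\LG}$ surjects onto it. This contradicts the fact that $\G$ is tame.
\end{proof}

\subsection{Coherence and full faithfulness}
\begin{prop}\label{prop:ff}
The functor $\Psi$ is fully-faithful, with values in $\Coh(\M)$.
\end{prop}
\begin{proof}
By linearity, it is enough to consider objects of $\HH_!$. By Proposition~\ref{prop:whit}, we have $\Psi(W*\Po)=W$ for $W\in\Perf(\M)$, and $\Psi$ is fully-faithful on morphisms out of $W*\Po$.

\step{1}{The case of $F=K_{\Sigma}*F''$ with $F''\in\HH_!$.}
We apply Lemma~\ref{lem:tel} to $F$ and the objects $(K_{\Sigma}\otimes V'_x)*\Po$. The objects $F^k$ are nilpotent, and the $\Psi(Q^k)$ are perfect. The colimit of the $\Psi(F^k)$ is supported on $\M_{\Sigma}$, and it is right orthogonal to all $K_{\Sigma}\otimes V'_x$. So it is zero.

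By Proposition~\ref{prop:ren}, $\Psi_1(F_1)$ is coherent. So for $k\gg0$, the map $\Psi(F)\to\Psi(F^k)$ is zero on cohomology sheaves at $\hbar=1$. By strictness it is zero on cohomology sheaves. Hence each $\mathcal H^i\Psi(F)$ is a quotient of $\mathcal H^i\Psi(Q^k)$, and $\Psi(F)$ is coherent.

Let $F'\in\HH_!$. By Proposition~\ref{prop:ren},
\[
\lim_k\Hom(F^k_1,F'_1)=\Hom(\operatorname{colim}_k\Psi_1F^k_1,\Psi_1F'_1)=0 .
\]
By Theorem~\ref{thm:strict}, each level of $H^i\Hom_{\hbar}(F^k,F')$ is a subspace of the finite-dimensional space $H^i\Hom(F_1^k,F'_1)$. So $\lim_k\Hom_{\hbar}(F^k,F')=0$, and
\[
\Hom_{\hbar}(F,F')=\lim_k\Hom_{\hbar}(Q^k,F')=\lim_k\Hom_\hbar(\Psi Q^k,\Psi F')=\Hom_\hbar(\Psi F,\Psi F').
\]

\step{2}{Coherence.}
Let $F\in\HH_!$. The complex $\G=\Psi(F)$ is strict, so it is bounded. Let $f_1,\dots,f_s$ be homogeneous generators of $I$, and let $\G_m$ be the Koszul complex of $\G$ for $f_1,\dots,f_m$. On $\Spec A$, the complex $K_{\Sigma}$ generates all perfect complexes supported on $\M_\Sigma$. So $\G_s$ is coherent by Step~1.

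We have $\mathcal H^i(\G_{m-1})/f_m\subset\mathcal H^i(\G_m)$. We lift generators and apply (N2) to the quotient. By descending induction on $m$, the module $N=\mathcal H^i(\G)$ is finitely generated after localizing at $\Div_{\Sigma}$.

It is also finitely generated after inverting $\hbar$. So there is a coherent graded equivariant submodule $N'\subset N$ which equals $N$ in both localizations. Since $N$ is torsion-free, the kernel of $\hbar$ on $N/N'$ embeds in $N'/\hbar N'$. It is therefore coherent, and it vanishes over a neighborhood of $\Div_{\Sigma}$. As $N/N'$ is $\hbar$-power torsion, we have $N=N'$ over this neighborhood. Since $\Sigma$ is arbitrary, $\G$ is coherent.

\step{3}{Full faithfulness.}
By Step~2, the cone of $\sHom(F,F')\to\sHom(\Psi F,\Psi F')$ is tame. By Step~1, it is right orthogonal to all $K_{\Sigma}\otimes V'_x$. So it is zero by (N1).
\end{proof}

\section{The Dolbeault geometric Langlands equivalence}\label{sec:proof}
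In this section, we specialize to $\hbar=0$ and forget the levels. Let $\cC_0\subset\LL(\Bun_G)$ be generated by the objects $F_0$ for $F\in\cC$. It is a $\Perf(\M_0)$-module. By Proposition~\ref{prop:ff}, we have a linear fully-faithful functor $\Psi_0\colon\cC_0\to\Coh(\M_0)$.

\subsection{Essential surjectivity}
\begin{thm}\label{thm:equiv}
We have $\cC_0=\LL(\Bun_G)$, and $\Psi_0$ is an equivalence which sends $\Po_0$ to $\OO_{\M_0}$.
\end{thm}
\begin{proof}
We take $F$ as in Proposition~\ref{prop:ren}, and set $\G=\Psi(F)$. We first show that $\G_0$ generates $\Coh(\M_0)$ under the action of $\Perf(\M_0)$. This means that the inner Hom out of $\G_0$ is conservative on $\IndCoh(\M_0)$, which is a local statement.

So we work on an affine open subset of $\Spec A'$ which is a derived zero locus in a smooth affine scheme. By the Koszul equivalence and Lemma~\ref{lem:triv}, the object $\G$ becomes a family over $\Aff$ of graded matrix factorizations of a fixed function $f$. The perfect complex $\G^{\vee}\otimes\G$ has closed support, which contains $\mathrm{Crit}(f)\times(\Aff\setminus0)$ by the choice of $F$. So $\G_0^{\vee}\otimes\G_0$ has support $\mathrm{Crit}(f)$.

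It follows that $\G_0$ is a generator, as in Stevenson's theorem~\cite{St}. Indeed, the Koszul complex of the partial derivatives of $f$ is generated by $\G_0^{\vee}\otimes\G_0$, since the two have the same support~\cite{BIK}. Any factorization $B$ is a summand of its tensor product with this Koszul complex. So $B$ is generated by $(B\otimes\G_0^{\vee})\otimes\G_0$, hence by $\G_0$. Therefore $\Psi_0\colon\cC_0\to\Coh(\M_0)$ is an equivalence.

In particular, $\cC_0$ has countably many generators. Let $B\in\LL(\Bun_G)$, and let $\K$ be its projection to the right orthogonal of $\cC_0$ in $\IndL(\Bun_G)$. Then $\K$ is countable. For each stratum, the right adjoint of $j_!\Upsilon$ preserves compact objects by~\eqref{eq:sod}. So it sends $\K$ to a countable object of $\IndL(\Z)$. Since $j_!\Upsilon(A_0)=\Delta_{\Z}(A)_0$ lies in $\cC_0$, this object is right orthogonal to all Hodge complexes. It is zero by Proposition~\ref{prop:detect}. By Theorem~\ref{thm:PT} we get $\K=0$, so $B\in\cC_0$. The last statement is Proposition~\ref{prop:whit}.
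\end{proof}

\subsection{Nilpotent singular supports}
\begin{lemma}\label{lem:nilp}
An object $B$ of $\LL(\Bun_G)$, or of $\Coh(\M_0)$, has nilpotent singular support if and only if $\Hom^*(B,B)$ is bounded.
\end{lemma}
\begin{proof}
Let $G'$ be $G$ or $\LG$, respectively, and let $\mathrm B$ be its classical Hitchin base. The ring $H^*(BG')$ acts on $B$. The object $B$ has nilpotent singular support if and only if the elements of positive degree act nilpotently, see~\cite[Lemma~4.17, Corollary~4.18]{PT}. So it is enough to show that $\Hom^*(B,B')$ is always finitely generated over $\OO(\mathrm B)\otimes H^*(BG')$.

By~\eqref{eq:sod}, we may work on a stack of semistable Higgs bundles. The direct sum of the local Ext sheaves is then a coherent sheaf on the stack of triples $(E,\phi,\psi)$, where $\psi$ is an infinitesimal automorphism of $(E,\phi)$. A polystable triple with $\psi$ nilpotent has $\psi=0$. Since the Hitchin map is proper, it follows that the good moduli space of this stack is proper over $\mathrm B\times\mathfrak g'\git G'$. This gives the finite generation.
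\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:hecke}}
\begin{proof}
We first suppose that $w$ is torsion. Let $F\in\HH_!$ have degree $\chi$ and central character $w$. The components of $\Psi(F)$ other than the one of type $(w,-\chi)$ are strict, and they vanish at $\hbar=1$ by Theorem~\ref{thm:dR}. So they vanish. Since every object of $\cC_0$ is generated by such $F_0$ under Hecke operators, $\Psi_0$ matches the components in the same way. Taking ind-completions in Theorem~\ref{thm:equiv}, we obtain~\eqref{eq:main} and Theorem~\ref{thm:hecke}.

On each side, the subcategory with nilpotent singular supports consists of the objects on which $H^{>0}(BG')$ acts locally nilpotently. It is generated by Koszul complexes of compact objects. So Lemma~\ref{lem:nilp} gives the second equivalence.

It remains to treat $g=0$ and arbitrary $w$. Suppose first that $w$ is the restriction of a character $\theta$ of $G$. Then we reduce to $w=0$. On the automorphic side, we tensor with the line bundle defined by $\theta$ at $x$. On the spectral side, we twist $\LG$-bundles by the central bundle $\theta(\OO_C(x))$.

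Otherwise both sides are zero. Indeed, a semistable $\LG$-bundle on $\mathbb P^1$ is induced by a central cocharacter of $\LG$, that is, by a character of $G$. So $\Hig_{\LG}(w)^{\sst}$ is empty. On the automorphic side, each center $\Z$ is a stack $BM$. By~\cite[Lemma~3.17]{PT}, an object of the corresponding summand of Theorem~\ref{thm:PT} has all its weights equal to the rational character of $G$ determined by $w$. A non-zero object would force this character to be integral and to restrict to $w$.
\end{proof}

\section{Some complementary results}
In this section, we give the two proofs which were postponed.

\subsection{Proof of Lemma~\ref{lem:tannaka}}\label{subsec:tannaka}
\begin{proof}
By a \textit{$\T$-point} of a stack $\X$, we mean a $\Lambda$-linear symmetric monoidal functor $\QCoh(\X)\to\T$. We use three general facts.
\begin{enumerate}
\item[(a)] Let $W\in\T$ be dualizable with $\wedge^{m+1}W=0$. Partial traces of the antisymmetrizers show that $\dim W$ is a root of $z(z-1)\cdots(z-m)$. They also show that $\wedge^{d+1}W=0$ on the factor of $\T$ where $\dim W=d$. There $\wedge^dW$ has dimension one and trivial symmetry, so it is invertible. By~\cite{Iw}, such objects are the same as $\T$-points of $B\GL_d$.
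\item[(b)] A $\T$-point lifts along an affine morphism if we are given a map from the corresponding algebra to the unit. The same holds for Weil restrictions of affine morphisms along flat proper curves. Indeed, pull-back to such a curve has a linear right t-exact left adjoint. It induces a left adjoint on connective commutative algebras, which commutes with base change to $\T$.
\item[(c)] A $\T$-point which kills a perfect complex factors through the complement of its support.
\end{enumerate}

We fix a faithful representation $V$. Let $\pi\colon C\to\mathbb P^1$ be the identity if $g=0$, and a double cover if $g=1$. We set $W_k=W_{V,\pi^*\OO(k)}$. By the Beilinson resolution,
\[
\pi_*\mathcal E_V(2)=\mathrm{Cone}(W_1\otimes\OO(-1)\to W_2\otimes\OO).
\]
By (a) and (b), this object is pulled back from a stack of representations of the Kronecker quiver. We now pass to a sequence of stacks, each open in or affine over the previous one.

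The object $\pi^*\pi_*\mathcal E_V$ is an extension of $\deg\pi$ twisted pull-backs of $\mathcal E_V$. So an exterior power of $\pi_*\mathcal E_V$ vanishes. By (c), we can restrict to the open substack where the universal cone is a vector bundle. A $\pi_*\OO_C$-module structure on a vector bundle is a section of an affine derived scheme over $\mathbb P^1$, since $\pi_*\OO_C$ is a colimit of free associative algebras on vector bundles. So by (b) we obtain a $\T$-point of the stack of vector bundles on $C$ which classifies $\mathcal E_V$.

A reduction to $\LG$ is a section of an affine morphism with fiber $\GL(V)/\LG$. An $\hbar$-connection is a descent datum along $C\times\Aff\to C_{\Hod}$, that is, a compatible system of sections of affine schemes of isomorphisms over finite flat thickenings of $C\times\Aff$. So (b) applies to both. We obtain a $\T$-point of a quasi-compact open substack of the stack of all $\hbar$-connections, which classifies the functor $V'\mapsto\mathcal E_{V'}$.

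If a $\LG$-bundle is unstable or has non-torsion degree, then its associated bundles have quotients of arbitrarily negative slope. So some $W_{V',L}$ has non-zero first cohomology there. Thus the complement of $\M$ is the union of the supports of the objects $\wedge^{n_{V',L}+1}W_{V',L}$, and by (c) we obtain a $\T$-point of $\M$.

The same tower shows that $\M$ is quasi-affine over $B\GL(W_1)\times B\GL(W_2)\times\Aff$. This gives the statement about generators.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ren}}\label{subsec:ren}
\begin{proof}
Let $\mathcal D\subset\mathrm{D\text{-}mod}(\Bun_G)$ consist of the objects which are coherent on quasi-compact open substacks and are $!$-extensions from one of them. We regard $\Coh(\LS)$ as a full subcategory of $\IndCoh_{\mathcal N}(\LS)$, using that the bounded below parts of $\IndCoh_{\mathcal N}$ and $\QCoh$ agree~\cite{AG}.

\step{1}{The de Rham equivalence identifies $\mathcal D$ with $\Coh(\LS)$.}
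We claim that both subcategories have the following intrinsic description. An object $B$ belongs to it if and only if there are endomorphisms $t_1,\dots,t_s$ of the identity functor, of positive degrees, such that the iterated cone $B/(t)$ is compact.

For the ``only if'' part on the spectral side, we take the classes given by generators of the invariant polynomials on ${}^L\mathfrak g$, see~\cite{AG}. On the automorphic side, we take generators of $H^*(BG)$ at $x$. Then $B/(t)$ is pushed forward from the stack of bundles framed at $x$. This stack has unipotent stabilizers, so $B/(t)$ is compact by~\cite{DG1,DG2}.

Conversely, suppose that $B/(t)$ is compact. An endomorphism of the identity of positive degree acts by zero on cohomology sheaves, by naturality with respect to truncations. So $B$ has locally bounded coherent cohomology. Compact objects have bounded Ext groups, so each $t_i$ acts locally nilpotently, and the functor $(-)/(t)$ is conservative. We apply this to the fiber of $B\to\tau^{\geq-m}B$ for $m\gg0$ on the spectral side, and to the cone of $j_!j^*B\to B$ for large $\U$ on the automorphic side. Both are zero, which proves the claim.

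\step{2}{Generators.}
We refine the Harder--Narasimhan stratification to a locally finite stratification by connected smooth strata $S$, each a topologically locally trivial gerbe over a smooth variety. We choose it so that all complexes with nilpotent characteristic variety have lisse $*$- and $!$-restrictions to the strata, see~\cite[Chapter~8]{KS}. We choose a point $y$ in each stratum. For each irreducible local system $\rho$ on its residual gerbe, let $F_{y,\rho}\in\HH_!$ be the $!$-extension. We claim that this countable family generates $\mathcal D$ under the action of $\Perf(\LS)$.

Otherwise, there is a non-zero countable $\K\in\mathrm{Ind}(\mathcal D)=\IndCoh(\LS)$ which is right orthogonal to all $W*F_{y,\rho}$. By countability, its local cohomology along the locus with some fixed semisimplification is non-zero. This object is again right orthogonal, so we replace $\K$ by it. By Theorem~\ref{thm:dR}~(ii), we can then write $\K=\operatorname{colim}\K^m$ with $\K^m\in\mathcal D$ nilpotent.

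Let $\mathbb L$ be a local system on a stratum $i_S\colon S\to\Bun_G$. Then $\Hom(i_{S!}\mathbb L,\K^m)$ is the cohomology of a lisse complex on the variety underlying $S$. Up to a shift, the fiber of this complex at $y$ is a finite sum of complexes $\Hom(F_{y,\rho},\K^m)$, and the colimit of these is zero. So $\Hom(i_{S!}\mathbb L,\K)=0$. Each $\K^m$ is a finite extension of shifts of such objects $i_{S!}\mathbb L$. Hence $\K=0$, a contradiction.

Finally, some coherent complex on $\LS$ has full singular support, and it is generated by finitely many of the $F_{y,\rho}$. We take $F$ to be their direct sum.
\end{proof}

\end{document}
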